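# Real cobordism and approximation by regular maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous map between spheres can be approximated by regular maps, settling a problem open since the 1980s. We deduce this from a general criterion: a continuous map from a compact nonsingular real variety to a nonsingular retract rational one is approximable by regular maps if and only if the class of its graph in Real cobordism is algebraic. We also prove the analogous criterion for approximating submanifolds by nonsingular algebraic subsets.

## 1. Introduction

A map between real algebraic sets is *regular* if its coordinates are quotients of polynomials whose denominators have no zeros on the source. We call a continuous map with compact source *approximable* if it is a uniform limit of regular maps. A basic problem of real algebraic geometry is to decide which maps are approximable. Its best-known case asks whether all maps $S^n\to S^k$ are.

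### Previous results

Bochnak and Kucharz answered the question for $k=1,2,4$ [BK1]. They also showed that a map into a homogeneous space is approximable if it is homotopic to a regular map [BK2]. Banecki [Ba1] settled $k=3,7$, completed the range $n\le k+5$, and treated the stable cases in which $k+1$ is divisible by a power of $2$ depending on $n-k$.

In [Ba2, Ba3], Banecki extended the equivalence between homotopy and approximation to nonsingular retract rational targets $Y$. In [Ba4] he proved that the classes with regular representatives form a subgroup $\pi_n^{\rm alg}(Y)\subset\pi_n(Y)$. This subgroup contains all Whitehead products, is everything for $n=1$, and can be proper for $n=2$.

Complete criteria were known for special targets, such as Grassmannians [BCR, Ch. 13], and for curves as sources. The curve case was recently extended to rationally connected targets [Cu].

### New results

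**Theorem A.** *For all $n,k\ge1$, every continuous map from $S^n$ or $\mathbb{RP}^n$ to $S^k$ is approximable. In particular, $\pi_n^{\rm alg}(S^k)=\pi_n(S^k)$.*

Let $G=\mathrm{Gal}(\mathbb C/\mathbb R)$, let $\sigma$ be its sign representation, and put $\rho=1+\sigma$. Let $MR$ be the Real cobordism spectrum, that is, $MU$ with complex conjugation. For a $G$-space $B$, write $MR^{q,j}(B)$ for its equivariant $MR$-cohomology in degree $q\rho+j$, and put $MR^q=MR^{q,0}$.

For a smooth real variety $V$, the Pontryagin–Thom construction defines a map from algebraic cobordism,
$$\mathrm{cl}:\Omega^q(V)\to MR^q(V(\mathbb C)).$$

Let $X,Y$ be smooth, projective and irreducible, with real points. Put $n=\dim X$ and $k=\dim Y$. A class on $X(\mathbb R)\times Y(\mathbb C)$ is *algebraic* if it is the restriction of an element of $\mathrm{cl}\,\Omega^*(X\times Y)$. A continuous map $f:X(\mathbb R)\to Y(\mathbb R)$ has the *graph class*
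$$\langle f\rangle=(f\times\mathrm{id})^*\mathrm{cl}[\Delta_Y]\in MR^k(X(\mathbb R)\times Y(\mathbb C)).$$

**Theorem B.** *If $Y$ is retract rational, the following are equivalent:*

1. *$f$ is approximable;*
2. *$f$ is homotopic to a regular map;*
3. *$\langle f\rangle$ is algebraic.*

Projectivity is no restriction. A compact nonsingular source has a smooth projective model, and compactifying the target does not affect approximability.

Theorem B identifies $\pi_n^{\rm alg}(Y(\mathbb R),y_0)$ as the preimage of the algebraic classes under the homomorphism $[f]\mapsto\langle f\rangle-\langle y_0\rangle$. It also shows that **approximability depends only on the stable homotopy class of $f$**. These consequences contain the subgroup and Whitehead product theorems of [Ba4].

Finally, let $M\subset X(\mathbb R)$ be a closed smooth submanifold of codimension $c\ge1$, with normal bundle $\nu$. Define $\{M\}\in MR^c(X(\mathbb R))$ by pulling back the Thom class along
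$$X(\mathbb R)_+\to \mathrm{Th}(\nu)\to\mathrm{Th}(\nu\otimes\mathbb C).$$

**Theorem C.** *The submanifold $M$ can be moved onto nonsingular algebraic subsets of $X(\mathbb R)$ by arbitrarily $C^\infty$-small isotopies if and only if $\{M\}$ is algebraic. This condition always holds in $S^n$ and in $\mathbb{RP}^n$.*

For $2\dim M<n$, Benoist [Be] proved a criterion in terms of unoriented bordism, and showed that it fails in general. Approximation in $\mathbb R^n$ was recently proved in [Na], improving on [AK]. The new content of Theorem C is a criterion valid for every $X$ and every codimension.

### Method

We embed $Y$ in a Hilbert scheme of points that retracts rationally onto it. This Hilbert scheme is again smooth and retract rational, so Banecki's approximation theorem applies to it. As the number of points grows, its real locus becomes a classifying space for Real cobordism. A moving lemma then realizes every algebraic class by a regular map.

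The device of enlarging the target and retracting appears in [Ba1] for orthogonal groups. Our retraction is modelled on the rational H-space structure of [Ba4].

## 2. Preliminaries

Varieties are quasi-projective over $\mathbb R$. For smooth irreducible $X$ with real points, a regular map on $X(\mathbb R)$ is the same as a rational map defined at all real points.

A variety is *retract rational* if a dense open subset is a retract of an open subset of affine space. If $Y$ is smooth, projective and retract rational, then $Y(\mathbb R)$ is connected [Ba2, Observation 6.1]. Moreover, the degree map $CH_0(Y_F)\to\mathbb Z$ is an isomorphism for every field $F\supset\mathbb R$ [CP, §1].

**Theorem 2.1** (Banecki [Ba2, Ba3]; see [Ba4, Theorem 1.3]). *Let $X$ be smooth projective and $V$ smooth and retract rational. Every continuous map $X(\mathbb R)\to V(\mathbb R)$ homotopic to a regular map is approximable. The approximations can be chosen to agree with it at a given point.*

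We recall a construction from [Ba4, §2]. Let $V$ be as above and $y_0\in V(\mathbb R)$. Choose an affine open $V'\supset V(\mathbb R)$, embedded as a closed subvariety of $\mathbb A^m$. There is a rational retraction $R=p/q:\mathbb A^m\dashrightarrow V'$ with $q(y_0)\ne0$. Since $p(y)=q(y)y$ on $V'$, Taylor expansion gives
$$\Gamma(y,v):=R(y+q(y)v)=\frac{y+p'(y,v)}{1+q'(y,v)},\tag{2.1}$$
where the polynomials $p',q'$ vanish at $v=0$. Thus $\Gamma$ is a morphism to $V'$ near $V'\times\{0\}$, and $\Gamma(y,0)=y$.

It follows that smooth approximable maps are approximable in the $C^\infty$ topology. Indeed, $\Gamma$ is submersive in $v$ at $(y,0)$ whenever $q(y)\neq0$. Composing finitely many such maps gives a map $\Gamma'$ that is submersive in its vector variable along a prescribed compact set. If $f$ is smooth and $f'$ is regular and uniformly close to $f$, then $f=\Gamma'(f',\xi)$ for a small smooth $\xi$. Now approximate $\xi$ by polynomials.

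We use algebraic cobordism as in [LM]. Its coefficient ring is the Lazard ring $\mathbb L=MU_*$, and
$$\Omega_*(V)/\mathbb L_{>0}\Omega_*(V)=CH_*(V).\tag{2.2}$$
By induction on dimension, any lifts of generators of $CH_*(V)$ generate $\Omega_*(V)$ over $\mathbb L$. The map $\mathrm{cl}$ commutes with products, pullbacks and projective pushforwards.

## 3. Hilbert schemes

For $Y$ smooth and geometrically irreducible, let $H=H_{d,N}(Y)$ parametrize pairs $(Z,\varphi)$. Here $Z\subset\mathbb A^N$ is a finite local complete intersection of length $d$, and $\varphi:Z\to Y$ is a morphism, whose values we call *labels*. Taking graphs identifies $H$ with an open subscheme of $\mathrm{Hilb}^d(\mathbb A^N\times Y)$. Let $\mathcal Z\to H$ be the universal family.

**Lemma 3.1.** *The scheme $H$ is smooth and irreducible, and $\mathcal Z\to\mathbb A^N\times Y$ is smooth. If $Y$ is retract rational, so is $H$.*

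*Proof.* A finite local complete intersection is unobstructed, so $H$ is smooth, with tangent space $H^0(Z,\mathcal N_Z)$. This space surjects onto each fibre of the normal bundle $\mathcal N_Z$. Hence the local equations of $\mathcal Z$ have independent differentials along $H$, and $\mathcal Z\to\mathbb A^N\times Y$ is smooth. By generic smoothness of $\mathcal Z\to H$, reduced schemes are dense in $H$. Thus $H$ is irreducible.

If an open set $U\subset Y$ is a retract of an open set $U'\subset\mathbb A^m$, then $H_{d,N}(U)$ is a retract of $H_{d,N}(U')$. The latter is rational. Indeed, generically the first coordinate embeds $Z$ in $\mathbb A^1$, and then $(Z,\varphi)$ is given by one monic polynomial of degree $d$ and $N-1+m$ polynomials of degree less than $d$. ∎

Let $K$ be a finite CW complex with trivial $G$-action. A *family* over $K$ is a continuous map $g:K\to H_{d,N}(Y)(\mathbb R)$. Its class is
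$$\langle g\rangle=(g\times\mathrm{id})^*\mathrm{cl}[\mathcal Z\to H\times Y]\in MR^k(K\times Y(\mathbb C)).$$
We add families by disjoint union, using an extra coordinate to separate them. The class is additive. A map $K\to Y(\mathbb R)$ is a family of length one, and its class is its graph class.

Suppose $W\to U$ is a finite flat morphism of smooth affine varieties, with $U$ connected, and $W\to Y$ is a morphism. An embedding $W\subset U\times\mathbb A^N$ then defines $g:U\to H$, and transverse base change gives
$$\langle g\rangle=\mathrm{cl}[W\to U\times Y]\big|_{U(\mathbb R)\times Y(\mathbb C)}.\tag{3.1}$$

Fix $y_0\in Y(\mathbb R)$. To *stabilize* a family is to increase $N$ and add copies of the constant family $y_0$.

**Lemma 3.2.** *Let $Y$ be smooth, projective and retract rational. If a stabilization of $f:X(\mathbb R)\to Y(\mathbb R)$ is approximable, then so is $f$.*

*Proof.* The stabilization is $j\circ f$, where
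$$j(y)=\{(e_0,y),(e_1,y_0),\dots,(e_d,y_0)\}$$
for distinct points $e_i\in\mathbb R^N$. It suffices to find a rational map $\mu:H_{d+1,N}(Y)\dashrightarrow Y$, defined along $j(Y(\mathbb R))$, with $\mu\circ j=\mathrm{id}$.

Take $R=p/q$ as in (2.1). Choose a polynomial $\lambda$ with $\lambda(e_0)=1$ and $\lambda(e_i)=0$ for $i>0$. For an ordered configuration of points $u_i$ with labels $x_i$, put $w_i=\lambda(u_i)/q(x_i)$ and
$$\mu=R\left(\frac{\sum_{i=0}^d w_ix_i}{\sum_{i=0}^d w_i}\right).$$
The argument of $R$ equals $x_0+q(x_0)v$, where
$$v=\frac{\sum_{i>0}w_i(x_i-x_0)}{\lambda(u_0)+q(x_0)\sum_{i>0}w_i}.$$
At $j(y)$ the function $v$ is regular and vanishes. Therefore $\mu=\Gamma(x_0,v)$ is regular there, with value $y$.

The map $\mu$ is symmetric, and ordered configurations form an étale cover of the locus of reduced schemes. So $\mu$ descends to a rational map on $H_{d+1,N}(Y)$ that is regular at $j(y)$. ∎

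## 4. The topology of families

Let $h(K;Y)$ be the quotient of $MR^k(K\times Y(\mathbb C))$ by the locally constant integer multiples of $\langle y_0\rangle$.

**Proposition 4.1.** *Let $Y$ be smooth, projective and irreducible, with $Y(\mathbb R)$ nonempty and connected. Every element of $h(K;Y)$ is the class of a family. Two families with the same class in $h(K;Y)$ have homotopic stabilizations.*

Let $r$ be equivariant Betti realization of motivic spaces over $\mathbb R$, and put $r_{\mathbb R}=(r-)^G$. Both functors preserve colimits and finite products. Let $\mathrm{Re}$ be the corresponding stable functor [HO]. It satisfies $\mathrm{Re}(MGL)=MR$. For every motivic spectrum $E$, adjunction gives
$$\chi_E:r_{\mathbb R}\Omega^\infty E\to(\Omega^\infty\mathrm{Re}\,E)^G.$$

**Lemma 4.2.** *The map $\chi_E$ is an equivalence for $E=MGL\wedge Y_+$.*

*Proof.* Recall that the *very effective* spectra are those generated under colimits and extensions by the suspension spectra of smooth varieties.

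*Exactness and connectivity.* Let $E'\to E\to E''$ be a cofibre sequence of very effective spectra. Both sides of $\chi$ turn it into a fibre sequence of grouplike spaces whose last map is surjective on $\pi_0$.

For the target, this holds because $(\mathrm{Re}\,E')^G$ is connective. For the source, Morel's connectivity theorem shows that $\Omega^\infty E\to\Omega^\infty E''$ is surjective on Nisnevich sheaves of components. So $\Omega^\infty E''$ is the bar construction for the action of $\Omega^\infty E'$ on $\Omega^\infty E$. The functor $r_{\mathbb R}$ preserves bar constructions and group objects, which proves the claim.

In particular, for $E$ very effective, both sides send $\Sigma^{2q,q}E=\Sigma^q(\mathbb G_m^{\wedge q}\wedge E)$ to $(q-1)$-connected spaces.

*The case $E=H\mathbb Z\wedge V_+$, with $V$ smooth projective.* By Voevodsky's cancellation theorem and [RØ], this is the motivic $\Omega$-spectrum with spaces $\mathbb Z_{\rm tr}(V_+\wedge(\mathbb P^1)^{\wedge j})$. By [SV, §6], $\mathbb Z_{\rm tr}(V)$ is the group completion of $\coprod_d\mathrm{Sym}^dV$.

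Realization takes the presheaf represented by any variety $S$, possibly singular, to $S(\mathbb C)$. Indeed, taking complex points sends abstract blow-up squares to equivariant homotopy pushouts. Hence $r$ factors through cdh localization [Vo, §4], and the assertion follows by resolution of singularities and induction on dimension.

The levelwise realization of $E$ therefore consists of the reduced free topological abelian groups $\mathbb Z[V(\mathbb C)_+\wedge S^{j\rho}]$. These form an equivariant $\Omega$-spectrum by the equivariant Dold–Thom theorem [dS]; compare [ABEH, §7.3]. So $\chi_E$ is an equivalence. Passing to retracts gives the same conclusion for $\Sigma^{2q,q}H\mathbb Z\wedge Y_+$.

*The slice filtration.* By the Hopkins–Morel–Hoyois theorem and [Sp] (see [Ho]), $MGL=f_0$ has a filtration with
$$f_q/f_{q+1}\simeq\Sigma^{2q,q}H\mathbb Z\otimes\mathbb L_q,$$
in which $\Sigma^{-2q,-q}f_q$ is very effective. By exactness, $\chi$ is an equivalence for every $(MGL/f_q)\wedge Y_+$. Letting $q$ grow and using the connectivity bound finishes the proof. ∎

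*Proof of Proposition 4.1.* Put $H(Y)=\coprod_d\operatorname{colim}_NH_{d,N}(Y)$. Disjoint union makes this a commutative monoid in motivic spaces. Garkusha and Neshitov [GN, Theorems 1.3 and 1.7], who denote it by $\mathrm{Emb}(-,Y)$, prove that
$$H(Y)^{\rm gp}\simeq\Omega^\infty(MGL\wedge Y_+).\tag{4.1}$$
See also [EHKSY]. The equivalence associates to a map $U_+\wedge(\mathbb P^1)^{\wedge N}\to Y_+\wedge MGL_N$ the inverse image of the zero section, with its map to $Y$. Thus on the universal family, which is smooth, (4.1) is the Pontryagin–Thom construction.

Let $\mathcal M=H(Y)(\mathbb R)=\coprod_d\mathcal M_d$. By (4.1), Lemma 4.2 and Atiyah duality,
$$[K,\mathcal M^{\rm gp}]\cong[K_+,MR\wedge Y(\mathbb C)_+]^G\cong MR^k(K\times Y(\mathbb C)),\tag{4.2}$$
and a family $g$ corresponds to $\langle g\rangle$. It remains to prove that
$$\mathcal M^{\rm gp}\simeq\mathbb Z\times\operatorname{hocolim}_d\mathcal M_d,$$
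where the transition maps add $y_0$. By the group completion criterion [BEH+, Proposition 5.1], it suffices to check two things.

*Each $\mathcal M_d$ is connected.* Every component contains a reduced scheme on which the first coordinate is injective. Since $Y(\mathbb R)$ and $Y(\mathbb C)$ are connected, we can move all its labels to $y_0$. Shrinking the other coordinates moves it into $\mathbb A^1$. There the subschemes of length $d$ form an affine space.

*The loop that cyclically permutes three points labelled $y_0$ is null-homotopic in $\mathcal M_3$.* Nonzero real binary cubic forms define subschemes of $\mathbb P^1$ of length three. Choosing generators of their coordinate algebras gives a map $\mathbb R^4\setminus\{0\}\to\mathcal M_3$. The real parts of $e^{i\theta}(x+iy)^3$, for $0\le\theta\le2\pi$, form a loop of cubics with three distinct real roots, and its monodromy is a 3-cycle. This loop contracts because $\mathbb R^4\setminus\{0\}$ is simply connected. ∎

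The group (4.2) is finitely generated, since $MR$ is built from finitely many cells $S^{q\rho}$ for each $q\ge0$.

## 5. Algebraic families and the proof of Theorem B

We need two elementary observations. Let $A$ be a very ample line bundle on a smooth projective variety $V$.

**Extrapolation.** For line bundles $L_i$, the function
$$m\longmapsto\prod_i c_1(L_i\otimes A^m)\in\Omega^*(V)$$
is killed by a power of the difference operator. Indeed, the formal group law expresses it as a finite sum of fixed monomials in Chern classes. The coefficients lie in the torsion-free ring $\mathbb L$ and are polynomials in $m$ over $\mathbb L\otimes\mathbb Q$. Hence, for every $m_0$, the value at $0$ is an integer combination of values at $m\ge m_0$.

**General position.** The sections of $A^m$ restrict on any irreducible projective curve to a space of dimension at least $m+1$. Let $V'\subset V$ be smooth and locally closed. Let $V'\to U$ be projective, with fibres of pure dimension $e\ge1$, where $U$ is smooth of dimension $n$. Let $L$ be globally generated on $V'$.

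Consider the linear system spanned by products of sections of $A^m$ with finitely many generators of $L$. The members containing a component of some geometric fibre have codimension at least $m+1-n$. So for $m>n$, a general real member has fibres of dimension $e-1$. It is smooth by Bertini's theorem, and hence flat over $U$.

**Lemma 5.1.** *Let $X,Y$ be any smooth projective varieties, with $X$ of pure dimension $n$, and let $e\ge0$. Then $\Omega_{n+e}(X\times Y)$ is generated by classes $[W\to X\times Y]$ with $W$ smooth projective and flat over $X$ of relative dimension $e$.*

*Proof.* Kollár and Voisin [KV, Theorem 1.6] prove that the Chow groups of a smooth projective variety over a field of characteristic zero are generated by classes
$$p_*\big(c_1(L_1)\cdots c_1(L_t)\big),$$
where $p$ is flat with smooth projective source $V$. The span of the corresponding cobordism classes is an $\mathbb L$-submodule. By (2.2) it is all of $\Omega_*(X\times Y)$; compare [Sm].

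By extrapolation, we may replace each $L_i$ by $L_i\otimes A^m$ with $m$ large. Now apply general position $t$ times to the flat morphism $V\to X$. ∎

Return to the hypotheses of Theorem B. Let $\mathcal A\subset h(X(\mathbb R);Y)$ be the image of $\Omega_n(X\times Y)$. Let $\mathcal S$ be the monoid of classes of regular families over $X(\mathbb R)$. Algebraic cobordism classes extend from open subsets, so $\mathcal S\subset\mathcal A$.

**Lemma 5.2.** *$\mathcal S=\mathcal A$.*

*Proof.* Call $\gamma\in\mathcal A$ *two-sided* if $s+\mathbb Z\gamma\subset\mathcal S$ for some $s$. It suffices to show that two-sided elements generate $\mathcal A$. Finitely many of them then do, so $\mathcal S$ contains a translate of $\mathcal A$, which is $\mathcal A$ itself.

*Step 1.* Since $CH_0(Y_{\mathbb R(X)})=\mathbb Z[y_0]$, the Chow groups of $X\times Y$ in dimensions at most $n$ are generated by $X\times\{y_0\}$ and by subvarieties that do not dominate $X$. Resolve these subvarieties and their images in $X$ compatibly.

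By (2.2), $\mathcal A$ is generated by the images of classes $(i\times\mathrm{id})_*\beta$, where $i:D\to X$ has smooth projective source of dimension less than $n$, and $\beta\in\Omega_n(D\times Y)$. Replacing $D$ by its product with a projective space, we may assume $\dim D=n-1$.

*Step 2.* Apply Lemma 5.1, with $e=0$, to the class of
$$D\times\mathbb P^1\to X\times(D\times\mathbb P^1),\qquad(z,t)\mapsto(i(z),z,t).$$
It is a signed sum of classes of maps $(\tau,w,l):W\to X\times D\times\mathbb P^1$ with $\tau$ finite flat. Put $L=l^*\mathcal O(1)$. Multiply by $c_1(\mathcal O(1))$, push forward to $X\times D$, and apply the resulting correspondence to $\beta$. This gives
$$(i\times\mathrm{id})_*\beta=\sum\pm(\tau\times\mathrm{id})_*\big(c_1(L)\,(w\times\mathrm{id})^*\beta\big).$$

Now apply Lemma 5.1, with $e=1$, to $(w\times\mathrm{id})^*\beta\in\Omega_{n+1}(W\times Y)$. We find that $\mathcal A$ is generated by the images of classes $p_*c_1(L)$ of the following form:

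- $p:V\to X\times Y$ has smooth projective source;
- $V\to X$ factors as a flat morphism $V\to W$ of relative dimension one, followed by a finite flat morphism $W\to X$;
- $L$ is pulled back from $W$, and $c_1(L)^2=0$.

*Step 3.* Choose $A$ very ample on $V$ and an affine open $U\subset X$ containing $X(\mathbb R)$. As $W_U$ is affine, $L^t$ is globally generated on $V_U$ for every $t\in\mathbb Z$.

For $m>n$, general position gives a section of $A^m\otimes L^t$ whose zero scheme is smooth, and finite flat over $U$. By (3.1), the image of $p_*c_1(A^m\otimes L^t)$ lies in $\mathcal S$. Since $c_1(L)^2=0$, the formal group law gives
$$p_*c_1(A^m\otimes L^t)=p_*c_1(A^m)+t\gamma_m,\qquad \gamma_m=p_*\big(c_1(A^m\otimes L)-c_1(A^m)\big).$$
Thus the image of $\gamma_m$ is two-sided for $m>n$. By extrapolation, $p_*c_1(L)=\gamma_0$ is an integer combination of these $\gamma_m$. ∎

**Proposition 5.3.** *A family over $X(\mathbb R)$ whose class lies in $\mathcal A$ has an approximable stabilization.*

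*Proof.* By Lemma 5.2, some regular family has the same class. By Proposition 4.1, the two become homotopic in some $H_{d,N}(Y)(\mathbb R)$ after stabilization. Apply Lemma 3.1 and Theorem 2.1. ∎

*Proof of Theorem B.* Sufficiently close maps are homotopic, so (1) implies (2).

A regular map extends to a morphism on an open set $U\supset X(\mathbb R)$. Resolve the closure of its graph without changing it over $U$. The resulting class in $\Omega^k(X\times Y)$ restricts to the graph class. So (2) implies (3).

Finally, (3) implies (1) by Proposition 5.3 and Lemma 3.2. ∎

## 6. Real quadrics and the proof of Theorem A

Call a smooth projective variety $V$ *good* if $\mathrm{cl}:\Omega^*(V)\to MR^*(V(\mathbb C))$ is surjective and $MR^{*,1}(V(\mathbb C))=0$.

Cobordism correspondences act compatibly on these groups. Idempotents and isomorphisms of Chow motives lift to cobordism motives [VY, §2]. So goodness makes sense for Chow motives, and is preserved by sums, summands and Tate twists.

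For $s\ge1$, let $Q_s$ be the projective quadric defined by a sum of $2^{s-1}+1$ squares. Its dimension is $b=2^{s-1}-1$. The *Rost motive* $\mathcal R_s$ is a summand of the motive of $Q_s$. For $s=1$ it is the motive of $\operatorname{Spec}\mathbb C$. For $s\ge2$, its projector becomes $[Q_s\times\mathrm{pt}]+[\mathrm{pt}\times Q_s]$ over $\mathbb C$.

Say that $V$ has *Rost type* if its motive is a sum of Tate twists of the unit motive and of the $\mathcal R_s$. Every smooth real quadric has Rost type, by Rost's decompositions of isotropic and excellent quadrics; see [KM, §7]. Projective spaces also have Rost type.

**Proposition 6.1.** *A product of two varieties of Rost type is good.*

*Proof.* The motive $\mathcal R_1$ is good, because $MR^{q,j}(G)=MU^{2q+j}(\mathrm{pt})$. If $V$ is a product as in the statement, the real scheme $V_{\mathbb C}$ has as its motive a sum of twists of $\mathcal R_1$, so it is good. Pullback followed by pushforward along $V_{\mathbb C}\to V$ is multiplication by $2$. Hence the obstructions to goodness of $V$ are killed by $2$. We localize at $2$ from now on.

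*Step 1: the point.* The spectrum $MR$ is a wedge of suspensions of $BPR$ by multiples of $\rho$. By Hu and Kriz [HK] (see also [GM, Appendix]), the coefficient ring of $BPR$ is the subring of
$$\mathbb Z_{(2)}[a,u^{\pm1},v_1,v_2,\dots]\big/\big(a^{2^{i+1}-1}v_i:i\ge0\big),\qquad v_0=2,$$
generated by $a$ and the elements $v_iu^{2^il}$, for $i\ge0$ and $l\in\mathbb Z$. In our grading, $a$, $u$ and $v_i$ have second index $-1$, $-4$ and $0$ respectively. Forgetting the action sends $a$ to $0$ and $u$ to $1$.

Put $\Pi_j=MR^{*,j}(\mathrm{pt})$. Take a nonzero monomial in the generators, other than a power of $a$, and let $i$ be the least index occurring in it. Its second index is
$$j=2^{i+2}m-t,\qquad m\in\mathbb Z,\quad 0\le t\le2^{i+1}-2.$$
If $j=0$, then $m=t=0$. If $j>0$, then $j\ge2^{i+1}+2$. In particular, if $j$ is $2^s$ or $2^s+1$, then $i\le s-2$, and reducing modulo $2^{i+2}$ forces $t=0$ and $j=2^s$. Consequently
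$$\Pi_0=\mathbb L,\qquad\Pi_1=\Pi_{2^s+1}=0,\qquad\Pi_{2^s}\cong I:=(v_0,\dots,v_{s-2})\subset\mathbb L,\tag{6.1}$$
where the identifications forget the action. In particular, the point is good.

*Step 2: the cohomology of $\mathcal R_s$, for $s\ge2$.* Let $T$ be the sphere $S^{2b}$ with the antipodal action. The cofibre sequence $T_+\to S^0\to S^{(2^s-1)\sigma}$ gives exact sequences
$$\Pi_j\to MR^{*,j}(T)\to\Pi_{j+2^s}\to\Pi_{j+1}.$$
By (6.1), $MR^{*,1}(T)=0$. Comparison with the nonequivariant sequence shows that $MR^*(T)$ injects into $MU^*(S^{2b})$, with image $\mathbb L\cdot1\oplus I\cdot[\mathrm{pt}]$.

The manifold $Q_s(\mathbb C)$ has dimension $2b$ and a free action, so there is an equivariant map $\psi:Q_s(\mathbb C)\to T$. Its orbit space is $\mathrm{Gr}_2(\mathbb R^{b+2})$, and therefore
$$\deg\psi\equiv w_1^{2b}[\mathrm{Gr}_2(\mathbb R^{b+2})]\equiv\frac1{b+1}\binom{2b}{b}\equiv1\pmod 2.$$
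Here $w_1$ is the class of the double cover, and the Catalan number is odd because $b+1$ is a power of $2$.

Let $\pi$ be a cobordism lift of the Rost projector. The module $\pi MU^*(Q_s(\mathbb C))$ is free on $\pi(1)$ and $[\mathrm{pt}]$. Thus the map of function spectra
$$\pi\psi^*:F(T_+,MR)\to\pi F(Q_s(\mathbb C)_+,MR)$$
is an underlying equivalence. Both spectra are cofree, since the actions on $T$ and $Q_s(\mathbb C)$ are free. So it is an equivariant equivalence.

It follows that $\pi MR^{*,1}(Q_s(\mathbb C))=0$, and that forgetting the action identifies
$$\pi MR^*(Q_s(\mathbb C))=\mathbb L\,\pi(1)\oplus I\,[\mathrm{pt}].\tag{6.2}$$

*Step 3: these classes are algebraic* (compare [VY]). The class $\pi(1)$ is algebraic. For $0\le i\le s-2$, let $P\subset Q_s$ be a smooth real linear section of dimension $m=2^i-1$. Note that $m<b/2$. By dimension and (6.2), $\pi\,\mathrm{cl}[P]=\lambda_i[\mathrm{pt}]$ with $\lambda_i\in I\cap\mathbb L_m$. Pushing forward to a point gives
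$$\lambda_i=\int_P\pi^{t}(1),$$
where $\pi^t$ is the transposed correspondence.

In complex codimensions less than $b/2$, the cohomology of the complex quadric is generated by powers of the hyperplane class $x$. So $\pi^t(1)|_P=1+\sum_{j=1}^m\mu_jx^j$ with $\mu_j\in\mathbb L_j$. Hence $\lambda_0=2$, and for $i\ge1$,
$$\lambda_i\equiv[P]+2\mu_m\quad\text{modulo decomposables}.$$

The Milnor number $s_m$ vanishes on decomposables, is even on $\mathbb L_m$, and is $2$ modulo $4$ on $v_i$. Also $s_m(P)=2(m+2-2^m)\equiv2\pmod4$. Since $\lambda_i\in I$, it follows that $\lambda_i$ is an odd multiple of $v_i$ modulo $(v_0,\dots,v_{i-1})$. Thus the $\lambda_i$ generate $I$, and $\mathcal R_s$ is good. In particular, every real quadric is good.

*Step 4: products.* It remains to treat $\mathcal R_r\otimes\mathcal R_s$ for $2\le s\le r$. Let $\pi$ be the projector of $\mathcal R_r$, and let $\Delta\subset Q_r\times Q_s$ be the graph of a linear inclusion $Q_s\subset Q_r$.

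On each fibre over $Q_s(\mathbb C)$, the algebraic classes $\pi(1)$ and $\pi[\Delta]$ restrict to a basis of $\pi MU^*(Q_r(\mathbb C))$. Induction over the free $G$-cells of $Q_s(\mathbb C)$ shows that they form a basis of $\pi MR^{*,*}((Q_r\times Q_s)(\mathbb C))$ over $MR^{*,*}(Q_s(\mathbb C))$. Since $Q_s$ is good, so is the tensor product of its motive with $\mathcal R_r$, and hence so is the summand $\mathcal R_r\otimes\mathcal R_s$. ∎

Let $X$ be either $\mathbb P^n$ or the quadric $x_1^2+\dots+x_{n+1}^2=x_0^2$. Its real locus is $\mathbb{RP}^n$ or $S^n$ respectively.

**Theorem 6.2.** *If $Y$ has Rost type, every class in $MR^*(X(\mathbb R)\times Y(\mathbb C))$ is algebraic. If $Y$ is also retract rational, every continuous map $X(\mathbb R)\to Y(\mathbb R)$ is approximable.*

*Proof.* In both cases $X$ contains, as a divisor, the quadric $D$ defined by a sum of $n+1$ squares. The complement $(X\setminus D)(\mathbb C)$ is $\{z\in\mathbb C^{n+1}:\sum z_i^2=1\}$ or its quotient by $\pm1$. It deformation retracts equivariantly onto $X(\mathbb R)$. So there is an exact Gysin sequence
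$$MR^q((X\times Y)(\mathbb C))\to MR^q(X(\mathbb R)\times Y(\mathbb C))\to MR^{q-1,1}((D\times Y)(\mathbb C)).$$
By Proposition 6.1, the first group is the image of $\mathrm{cl}$ and the last group vanishes. This proves the first assertion. The second follows from Theorem B. ∎

*Proof of Theorem A.* The sphere $S^k$ is the real locus of a smooth projective quadric. This quadric has Rost type, and it is rational by stereographic projection. Apply Theorem 6.2. Base points can be preserved by Theorem 2.1. ∎

## 7. Proof of Theorem C

Let $\Sigma\to V$ be a projective morphism of smooth varieties that is a closed immersion of codimension $c$ over an open set $V^0$. If $g:X(\mathbb R)\to V^0(\mathbb R)$ is smooth and transverse to $\Sigma(\mathbb R)$, naturality of Thom classes gives
$$g^*\mathrm{cl}[\Sigma\to V]=\{g^{-1}\Sigma(\mathbb R)\}.\tag{7.1}$$

**Necessity.** The class $\{M\}$ is invariant under isotopy. If $M$ is a nonsingular algebraic subset, apply (7.1) to a resolution of its Zariski closure, with $g$ the identity.

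**Sufficiency.** Take $Y=\mathbb P^c$, with coordinates $t_0,\dots,t_c$. Put $o=[1:0:\dots:0]$ and choose $y_0$ in the hyperplane $\mathbb P^{c-1}=\{t_0=0\}$.

Let $\Sigma\subset\mathcal Z$ be the fibre over $o$. It is smooth by Lemma 3.1. The finite morphism $\Sigma\to H$ is a closed immersion of codimension $c$ over the open set $H^0$ where its fibres have length at most one. Call a smooth family *adapted* if it takes values in $H^0$, is transverse to $\Sigma$, and pulls $\Sigma$ back to $M$. We will construct an adapted family with algebraic class.

*Step 1: a family near $M$.* Identify a closed tubular neighbourhood $B$ of $M$ with a disc bundle in $\nu$. Fix $m>n$. For $z\in M$, consider the $\nu_z$-valued forms $w$ of degree $m$ on $\mathbb P^c$ that vanish at $o$. Call $w$ *bad* if $xt_0^m+w$ has infinitely many complex zeros for some $x\in\nu_z$.

By the count in Section 5, the $c$-tuples of degree $m$ forms with infinitely many common zeros have codimension at least $m+1$. So the bad forms make up a $GL(\nu_z)$-invariant semialgebraic set of codimension at least $m+1-c>\dim M$. A generic smooth section $z\mapsto w_z$ avoids them.

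For $(z,x)\in B$, let $Z_{z,x}\subset\mathbb P^c$ be the zero scheme of $xt_0^m+w_z$, labelled by its inclusion. The coordinate algebras of these complete intersections form a smooth vector bundle on $B$. Finitely many spanning sections embed the schemes in $\mathbb A^N$ and give a smooth family over $B$. The equations of $\Sigma$ pull back to
$$(xt_0^m+w_z)(o)=x,$$
so this family is adapted.

*Step 2: normalization.* By the projective bundle formula, $MR^c(K\times\mathbb P^c(\mathbb C))$ is the direct sum of two subgroups. The first consists of the classes pulled back from $K$. The second is the image of the injective pushforward from $K\times\mathbb P^{c-1}(\mathbb C)$, and is the kernel of restriction to $K\times\{o\}$.

Call a family *normalized* if its class in $h(K;\mathbb P^c)$ is represented by the pullback of $\langle g\rangle|_{K\times\{o\}}$. Scaling $t_0$ deforms labels in $\mathbb P^c\setminus\{o\}$ into $\mathbb P^{c-1}$. So Proposition 4.1, applied to $\mathbb P^{c-1}$, has two consequences:

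- Every family can be normalized by adding a family with labels in $\mathbb P^c\setminus\{o\}$.
- A normalized family with labels in $\mathbb P^c\setminus\{o\}$ is, after stabilization, homotopic to a constant through families with such labels.

Adding a smooth family with labels in $\mathbb P^c\setminus\{o\}$ preserves adaptedness.

*Step 3: extension and approximation.* Normalize the family of Step 1. On $\partial B$ its labels avoid $o$, so after stabilization it is null-homotopic there through families avoiding $o$. Use this homotopy on an outer collar, extend by a constant, and smooth the result away from $M$. This gives an adapted family over $X(\mathbb R)$. Normalize it again, and call the result $g$.

By (7.1), $\langle g\rangle|_{X(\mathbb R)\times\{o\}}=\{M\}$. Since $g$ is normalized and $\{M\}$ is algebraic, the class of $g$ lies in $\mathcal A$. By Proposition 5.3 and Section 2, a stabilization of $g$ has regular approximations $g'$ in the $C^\infty$ topology. By transversality, the sets $g'^{-1}\Sigma(\mathbb R)$ are nonsingular algebraic subsets, obtained from $M$ by arbitrarily small isotopies.

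The last assertion of Theorem C follows from Theorem 6.2 with $Y$ a point. ∎
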